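\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{mathtools,amssymb,enumerate}
\usepackage[total={16cm,24cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\defeq}{\coloneqq}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Ind}{\mathcal{I}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dbar}{\bar\partial_b}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Canceling operators on stratified groups]{A necessary and sufficient condition for limiting Sobolev inequalities on stratified homogeneous groups}
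\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the homogeneous left-invariant differential operators on a stratified group that satisfy the limiting Sobolev inequality: they are the maximally hypoelliptic operators whose range contains no Dirac mass. This settles a question of Van Schaftingen and Yung. The inequality then holds in the optimal Lorentz space and in the strong form of Bourgain and Brezis. The method also solves the Euclidean Bourgain--Brezis problem for Hodge systems in the critical Besov and Triebel--Lizorkin spaces with \(1<p<\infty\) and \(1<q\le\infty\).
\end{abstract}

\maketitle

\section{Introduction}

Let \(V\) and \(E\) be real inner product spaces of finite dimension, and let \(A(D)\) be a homogeneous constant coefficient operator of order \(k\ge1\) from \(V\) to \(E\) on \(\R^n\), \(n\ge2\). Following the work of Bourgain and Brezis \cite{BB03,BB07}, Van Schaftingen \cite{VS13} proved that
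\[
 \|D^{k-1}u\|_{L^{n/(n-1)}}\le C\|A(D)u\|_{L^1}
\]
holds for all \(u\in C_c^\infty(\R^n;V)\) exactly when the symbol \(A(\xi)\) is injective for \(\xi\neq0\) and \(\bigcap_{\xi\ne0}A(\xi)[V]=\{0\}\). For such operators the following are also known:
\begin{enumerate}[(a)]
\item Hardy inequalities hold \cite{BVS}, and so does an \(L^\infty\) estimate when \(k\ge n\); for the latter, Rai\c{t}\u{a} \cite{Raita} found the weaker condition that is necessary and sufficient;
\item \(L^{n/(n-1)}\) can be replaced by the Lorentz space \(L^{n/(n-1),1}\) (Stolyarov \cite{Sto22}; see also Hernandez and Spector \cite{HS} for divergence-free fields);
\item \(L^1\) can be replaced by \(L^1+\dot W^{-1,n/(n-1)}\) (\cite{BB07} and \cite[Section 9]{VS13}).
\end{enumerate}

We are concerned with the same questions on a stratified homogeneous group \(G\), with Lie algebra \(\g=\bigoplus_{j\ge1}\g_j\) and homogeneous dimension \(Q=\sum_j j\dim\g_j\ge2\). Fix a basis \(X_1,\dots,X_m\) of \(\g_1\). Write \(X_\gamma=X_{\gamma_1}\dotsm X_{\gamma_k}\) for \(\gamma\in\Ind_k\defeq\{1,\dots,m\}^k\), and \(D^ku=(X_\gamma u)_{\gamma\in\Ind_k}\). Given \(A^\gamma\in\End(V;E)\), we consider the operator \(A(D)=\sum_{\gamma\in\Ind_k}A^\gamma X_\gamma\) and the inequality
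\begin{equation}\label{eq:sob}
 \|D^{k-1}u\|_{L^{Q/(Q-1)}}\le C\|A(D)u\|_{L^1},\qquad u\in C_c^\infty(G;V).
\end{equation}
Chanillo and Van Schaftingen \cite{CVS} proved a duality estimate on \(G\), from which Baldi, Franchi and Pansu \cite{BFP} derived such inequalities for the Rumin complex. Wang and Yung \cite{WY} obtained the analogue of (c) for the \(\dbar\) complex in certain degrees. The most general result on \eqref{eq:sob} that we know of is due to Van Schaftingen and Yung \cite{VSY}. They proved \eqref{eq:sob}, with the corresponding Hardy and \(L^\infty\) estimates, under two hypotheses:
\begin{enumerate}[(i)]
\item \(A(D)\) is \emph{maximally hypoelliptic}: \(\|D^ku\|_{L^2}\le C\|A(D)u\|_{L^2}\) on \(C_c^\infty(G;V)\);
\item \(L(D)\circ A(D)=0\) for some operator \(L(D)=\sum_{\beta\in\Ind_l}B^\beta X_\beta\) whose symmetrized symbol \(\Sym(L)(\xi)=\sum_\beta B^\beta\xi_{\beta_1}\dotsm\xi_{\beta_l}\) satisfies \(\bigcap_{\xi\in\R^m}\ker\Sym(L)(\xi)=\{0\}\).
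\end{enumerate}
They asked whether (i) and (ii) are necessary.

We show that (i) is necessary, that (ii) is not, and we identify the condition that replaces (ii). With \(\delta\) the Dirac mass at the identity, let
\[
 E_A\defeq\{e\in E : A(D)u=\delta e\text{ for some }u\in\D'(G;V)\},
\]
and call \(A(D)\) \emph{canceling} if \(E_A=\{0\}\). Under (i), this can be read off from the irreducible representations of \(G\), and on \(\R^n\) it is the usual condition (Proposition~\ref{prop:cancel}). Our main result, Theorem~\ref{thm:main}, states that
\[
 \text{\eqref{eq:sob} holds}\iff A(D)\text{ is maximally hypoelliptic and canceling.}
\]
It also states that \eqref{eq:sob} then improves to
\begin{equation}\label{eq:strong}
 \|D^{k-\ell}u\|_{L^{p,r}}\le C\Big(\|f\|_{L^1}+\sum_{\beta\in\Ind_\ell}\|g_\beta\|_{L^{p,r}}\Big)
 \quad\text{whenever}\quad A(D)u=f+\sum_{\beta\in\Ind_\ell}X_\beta g_\beta ,
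\end{equation}
where \(1\le\ell\le\min\{k,Q-1\}\), \(p=Q/(Q-\ell)\) and \(1\le r\le\infty\). This contains both (b) and (c). We know of no earlier proof of \eqref{eq:strong} with \(r=1\) and \(g_\beta\neq0\), even on \(\R^n\). Among maximally hypoelliptic operators, we also characterize those that satisfy the Hardy and \(L^\infty\) estimates (Theorem~\ref{thm:hardy}).

On every non-abelian \(G\) there are operators that satisfy \eqref{eq:sob} but not (ii) (Proposition~\ref{prop:ex1}). On the Heisenberg group \(\mathbb H^n\) we obtain
\begin{equation}\label{eq:dbar}
 \|u\|_{L^{Q/(Q-1),1}}\le C\big(\|\dbar u\|_{L^1}+\|\dbar^*u\|_{L^1}\big)
\end{equation}
for \((0,q)\)-forms with \(1\le q\le n-1\) (Proposition~\ref{prop:ex2}). The degrees \(1\) and \(n-1\) require extra assumptions in \cite{Yung,WY}, and the Euclidean analogue fails in those degrees. For \(n=2\) the operator in \eqref{eq:dbar} has no nonzero compatibility operator \(L(D)\) at all.

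There is also a Euclidean consequence. The Bourgain--Brezis problem for Hodge systems asks whether every \(l\)-form in \(\dot B^{n/p}_{p,q}(\R^n)\) or \(\dot F^{n/p}_{p,q}(\R^n)\) has the same differential as a bounded form in the same space. It was solved in \(\dot F^{n/p}_{p,q}\) for \(n<p+l\) by Bousquet, Russ, Wang and Yung \cite{BRWY}. Ars\'enio \cite{Ars1,Ars2} recently solved it in \(\dot B^{n/p}_{p,q}\) for \(1\le q\le p\le2\) and in \(\dot F^{n/p}_{p,q}\) for \(1<p\le q\le2\); see also \cite{Dai} for Sobolev spaces. Theorem~\ref{thm:hodge} covers all \(1<p<\infty\) and \(1<q\le\infty\).

In place of \(L(D)\) we use Schwartz solutions of \(A^t(D)\Phi=0\) with a prescribed value at one point. These are fed into an estimate for potentials, Theorem~\ref{thm:pot}. Its proof borrows a central idea from Ayoush, Stolyarov and Wojciechowski \cite{ASW} and Stolyarov \cite{Sto22,Sto26}: the increments of the \(L^1\) norm along the heat flow are summable, and where they are small the function behaves like a positive measure that cannot concentrate. We replace their Gaussian monotonicity formula and their compactness and combinatorial arguments by a pointwise recursion between consecutive scales, followed by a good-\(\lambda\) inequality in the manner of Muckenhoupt and Wheeden \cite{MW}. The necessity proofs adapt the Euclidean test functions of \cite{VS13,Raita}.

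\section{Set up and preliminaries}

The identity of \(G\) is \(0\), the dilations are \(\delta_t\), and \(\|x\|\) is a symmetric homogeneous norm, smooth away from \(0\). We let \(d\) be the left-invariant Carnot--Carath\'eodory distance, with balls \(B(x,t)\), and put \(\rho(x)\defeq d(0,x)\simeq\|x\|\). The Hardy--Littlewood maximal operator is \(\M\). For \(1<p<\infty\) we use the Lorentz quasinorm
\[
 \|g\|_{L^{p,r}}=\big\|\lambda\,|\{|g|>\lambda\}|^{1/p}\big\|_{L^r(d\lambda/\lambda)},
\]
which is equivalent to a norm. The formal adjoint of \(A(D)\) is \(A^t(D)\). Convolution is given by \(f*K(x)=\int K(y^{-1}x)f(y)\,dy\). Thus \(X_i(f*K)=f*X_iK\) and \((X_if)*K=f*X_i^RK\), where \(X_i^R\) is the right-invariant field associated with \(X_i\).

Let \(\Lap=-\sum_iX_i^2\). Then \(e^{-\tau\Lap}f=f*h_\tau\), where \(h_\tau=\tau^{-Q/2}h_1\circ\delta_{\tau^{-1/2}}\) and \(h_1\) is a nonnegative Schwartz function of integral \(1\) with \(h_1(x^{-1})=h_1(x)\) \cite[Chapter 1]{FS82}. By Hulanicki's theorem, \(\chi(\Lap)\) has a Schwartz kernel, of integral \(\chi(0)\), whenever \(\chi\in C_c^\infty(\R)\) \cite[Section 4.5]{FR}.

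We use the following result of \cite[Theorem 3.3 and its proof]{VSY}, where \(\Gamma\) is denoted by \(\tilde{\mathcal K}\).

\begin{theorem}\label{thm:VSY}
The operator \(A(D)\) is maximally hypoelliptic if and only if \(A^t(D)A(D)\) is hypoelliptic. In that case there is an \(\End(E;V)\)-valued function
\[
 \Gamma=\Gamma_0+P\log\|x\|,
\]
where \(\Gamma_0\) is smooth on \(G\setminus\{0\}\) and homogeneous of degree \(k-Q\), and \(P\) is a homogeneous polynomial of degree \(k-Q\) (zero if \(k<Q\)), such that
\begin{enumerate}[(a)]
\item \(A^t(D)A(D)(\Gamma e)=A^t(D)(\delta e)\) for every \(e\in E\);
\item for \(u\in C_c^\infty(G;V)\), the function \(u-(A(D)u)*\Gamma\) is a polynomial of homogeneous degree at most \(k-Q\) (zero if \(k<Q\)).
\end{enumerate}
\end{theorem}

In particular, if \(1\le\ell\le\min\{k,Q-1\}\) and \(\gamma\in\Ind_{k-\ell}\), then \(X_\gamma\Gamma\) is a \emph{kernel of type \(\ell\)}, that is, a function smooth on \(G\setminus\{0\}\) and homogeneous of degree \(\ell-Q\). Moreover
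\begin{equation}\label{eq:rep}
 X_\gamma u=(A(D)u)*X_\gamma\Gamma .
\end{equation}

For a unitary representation \(\pi\) of \(G\) on \(\Hil_\pi\), with smooth vectors \(\Hil_\pi^\infty\), set \(d\pi(A)\defeq\sum_\gamma A^\gamma\otimes d\pi(X_\gamma)\). We need the theorem of Helffer and Nourrigat \cite{HN} for systems; see \cite[Theorem 2.8 and Corollary 2.10]{DH}, applied to \(A^t(D)A(D)\).

\begin{theorem}\label{thm:HN}
If \(d\pi(A)\) is injective on \(V\otimes\Hil_\pi^\infty\) for every nontrivial irreducible unitary representation \(\pi\), then \(A^t(D)A(D)\) is hypoelliptic.
\end{theorem}

Finally, for a matrix-valued function \(\varphi\) and \(j\in\Z\), we write
\[
 T_j^\varphi f(x)\defeq2^{jQ}\int_G\varphi\big(\delta_{2^j}(x^{-1}y)\big)f(y)\,dy .
\]
Fix \(\zeta\in C_c^\infty(G\setminus\{0\})\) with \(\sum_j\zeta\circ\delta_{2^j}=1\) on \(G\setminus\{0\}\). If \(K\) is a kernel of type \(s\in(0,Q)\) and \(K_j\defeq(\zeta\circ\delta_{2^j})K\), then
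\begin{equation}\label{eq:pieces}
 f*K_j=2^{-js}T_j^\varphi f,\qquad\text{where }\varphi(y)=(\zeta K)(y^{-1}).
\end{equation}

\section{The canceling condition}

Hypothesis (ii) implies that \(A(D)\) is canceling. Indeed, if \(e\in E_A\) then \(L(D)(\delta e)=0\). Testing this on the \(l\)-th powers of linear functions of the first layer gives \(\Sym(L)(\xi)e=0\) for all \(\xi\). The next proposition describes \(E_A\) without any reference to \(L(D)\).

\begin{proposition}\label{prop:cancel}
Let \(A(D)\) be maximally hypoelliptic and let \(e\in E\). The following are equivalent:
\begin{enumerate}[(a)]
\item \(e\in E_A\);
\item \(A(D)(\Gamma e)=\delta e\);
\item \(\langle e,\Phi(0)\rangle=0\) for every \(\Phi\in\Sch(G;E)\) with \(A^t(D)\Phi=0\);
\item \(e\otimes\Hil_\pi\) is contained in the closure of \(d\pi(A)[V\otimes\Hil_\pi^\infty]\) for every nontrivial irreducible unitary representation \(\pi\).
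\end{enumerate}
\end{proposition}

On \(\R^n\), condition (d) says that \(e\in\bigcap_{\xi\ne0}A(\xi)[V]\).

\begin{proof}
Put \(\omega\defeq\delta e-A(D)(\Gamma e)\). By Theorem~\ref{thm:VSY}, \(A^t(D)\omega=0\). Since \(A(D)\) annihilates \(Pe\), the distribution \(\omega\) is homogeneous of degree \(-Q\). Hence \(\omega\) vanishes as soon as it is smooth.

If \(A(D)u=\delta e\), then \(A^t(D)A(D)(u-\Gamma e)=0\). So \(u-\Gamma e\) is smooth, and so is \(\omega=A(D)(u-\Gamma e)\). Thus (a) implies (b). Clearly (b) implies (a), and it implies (c) because \(\Gamma\) is tempered.

Let \(\psi\) be the kernel of \(\chi(\Lap)\), where \(\chi\in C_c^\infty((0,\infty))\) is real. We claim that \(U\defeq\psi*\Gamma e\) is a Schwartz function. For every \(M\) we have \(\psi=\Lap^M\psi_M\) with \(\psi_M\in\Sch\), so that
\[
 X_\gamma U=\psi_M*X_\gamma(\Lap^R)^M\Gamma e,\qquad \Lap^R\defeq-\textstyle\sum_i(X_i^R)^2 .
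\]
When \(2M>k\), the second factor is a compactly supported distribution plus a function that is \(O((1+\|x\|)^{k-Q-2M})\). The claim follows since \(M\) is arbitrary.

Assume (c). The function \(\Phi\defeq\psi*\omega=\psi e-A(D)U\) is Schwartz and \(A^t(D)\Phi=0\). Applying (c) to its left translates gives \(\langle e,\Phi\rangle\equiv0\). Therefore
\[
 \int|\Phi|^2=\int\psi\,\langle e,\Phi\rangle-\int\langle U,A^t(D)\Phi\rangle=0 .
\]
Now let \(\phi_t\) be the kernel of \(\chi_0(t^2\Lap)\), where \(\chi_0\in C_c^\infty(\R)\) equals \(1\) near \(0\). Taking \(\psi=\phi_t-\phi_1\) and letting \(t\to0\), we find that \(\omega=\phi_1*\omega\) is smooth. This proves (b).

For (d), write \(\hat F(\pi)=\int F(x)\pi(x)^*\,dx\), so that \(\widehat{X_iF}(\pi)=d\pi(X_i)\hat F(\pi)\) for Schwartz \(F\). If (b) holds, then \(A(D)U=\psi e\), whence \(e\otimes\hat\psi(\pi)v=d\pi(A)\hat U(\pi)v\) for \(v\in\Hil_\pi\). Here \(\hat\psi(\pi)=\chi(d\pi(\Lap))\), and the self-adjoint operator \(d\pi(\Lap)\) is injective \cite[Section 4.1]{FR}. As \(\chi\) and \(v\) vary, the vectors \(\hat\psi(\pi)v\) are therefore dense, and (d) follows.

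Conversely, assume (d) and let \(\Phi\) be as in (c). Then \(\hat\Phi(\pi)v\) is orthogonal to the range of \(d\pi(A)\), hence to \(e\otimes\Hil_\pi\). So the Fourier transform of \(\langle e,\Phi\rangle\) vanishes at every nontrivial \(\pi\), and \(\langle e,\Phi\rangle=0\) by Plancherel's theorem.
\end{proof}

The values \(\Phi(0)\) in (c) thus fill the subspace \(E_A^\perp\). Choosing the rows of a matrix one at a time, and using the invariance of \(A^t(D)\Phi=0\) under left translations and dilations, we obtain the following.

\begin{corollary}\label{cor:Phi}
Let \(A(D)\) be maximally hypoelliptic and let \(c\colon E\to F\) be a linear map, into a finite dimensional space, that vanishes on \(E_A\). There is \(\Phi\in\Sch(G;\End(E;F))\) such that \(\Phi(0)=c\) and
\[
 \int_G\Phi\big(\delta_t(x^{-1}y)\big)A(D)u(y)\,dy=0\qquad\text{for all }u\in C_c^\infty(G;V),\ x\in G,\ t>0 .
\]
\end{corollary}

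\section{Estimates for potentials}

No differential operator appears in this section.

\begin{theorem}\label{thm:pot}
Let \(\Phi\in\Sch(G;\End(E;E))\) satisfy \(\Phi(0)=\id\), and let \(\varphi\in\Sch(G;\End(E;F))\). Let \(0<s<Q\), \(p=Q/(Q-s)\) and \(1\le r\le\infty\). Then for all \(f\in L^1(G;E)\),
\begin{align}
 \Big\|\sum_{j\in\Z}2^{-js}|T_j^\varphi f|\Big\|_{L^{p,r}}
 &\le C\Big(\|f\|_{L^1}+\Big\|\sup_{j\in\Z}2^{-js}|T_j^\Phi f|\Big\|_{L^{p,r}}\Big),\label{eq:potF}\\
 \big\|\big(2^{-js}\|T_j^\varphi f\|_{L^p}\big)_j\big\|_{\ell^r}
 &\le C\Big(\|f\|_{L^1}+\big\|\big(2^{-js}\|T_j^\Phi f\|_{L^p}\big)_j\big\|_{\ell^r}\Big).\label{eq:potB}
\end{align}
\end{theorem}

We first introduce some notation. Let \(N\defeq Q+1\), \(w\defeq(1+\rho)^{-N}\) and \(W_j\defeq T_j^w\). The operators \(W_j\) are symmetric and uniformly bounded on \(L^1\) and \(L^p\). For \(g\ge0\) we have
\begin{gather}
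 W_jg(x)\le\big(1+2^jd(x,y)\big)^NW_jg(y),\label{eq:harnack}\\
 W_jg\le C\M g,\qquad\|W_jg\|_{L^{p,1}}\le C2^{js}\|g\|_{L^1},\label{eq:Wbounds}\\
 C^{-1}W_jg\le W_jW_lg\le CW_jg\qquad\text{if }l\ge j.\label{eq:WW}
\end{gather}
The first two lines follow from the triangle inequality, the decay of \(w\) and Minkowski's inequality. After scaling, \eqref{eq:WW} says that \(\int w(y)\,2^{lQ}w(\delta_{2^l}(y^{-1}z))\,dy\simeq w(z)\) for \(l\ge0\). For the lower bound, integrate over \(B(z,2^{-l})\) only. For the upper bound, note that the first factor is at most \(Cw(z)\) when \(d(y,z)\le1+\rho(z)/2\), and the second factor is at most \(Cw(z)\) otherwise.

Given \(f\in L^1(G;E)\), put \(f_j\defeq e^{-4^{-j}\Lap}f\) and \(H_j\defeq e^{-3\cdot4^{-j-1}\Lap}\), so that \(f_j=H_jf_{j+1}\). Define
\[
 \eta_j\defeq H_j|f_{j+1}|-|f_j|\ge0,\qquad\Delta_j\defeq\sum_{l\ge j}2^{j-l}W_j\eta_l .
\]
Since \(\int\eta_j=\|f_{j+1}\|_{L^1}-\|f_j\|_{L^1}\), we have \(\sum_j\|\eta_j\|_{L^1}\le\|f\|_{L^1}\). By \eqref{eq:Wbounds},
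\begin{equation}\label{eq:Delta}
 \sum_{j\in\Z}2^{-js}\|\Delta_j\|_{L^{p,1}}\le C\|f\|_{L^1}.
\end{equation}

Theorem~\ref{thm:pot} will follow from three pointwise inequalities.

\begin{proposition}\label{prop:rec}
There are \(\nu\in\N\) and \(\varepsilon>0\), depending only on \(G\) and \(\Phi\), such that the functions \(\mu_j\defeq W_j|f_{j+\nu}|\) satisfy, at every point of \(G\),
\begin{align}
 \mu_{j+1}&\le2^{Q-\varepsilon}\mu_j+C\big(\Delta_j+|T_j^\Phi f|\big),\label{eq:A}\\
 W_j\mu_l&\le C\Big(\mu_j+\sum_{i=j}^{l+\nu}W_j\Delta_i\Big)\qquad\text{if }l\ge j,\label{eq:B}\\
 |T_j^\varphi f|&\le C(\mu_j+\Delta_j).\label{eq:C}
\end{align}
The constants do not depend on \(f\), \(j\) or \(l\).
\end{proposition}

A Dirac mass would make \(\mu_j\) grow by the factor \(2^Q\) at each step. The gain of \(\varepsilon\) in \eqref{eq:A} is the only place where the condition \(\Phi(0)=\id\) is used. We start with a lemma.

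\begin{lemma}\label{lem:heat}
For \(j\le l\le n\) and any matrix-valued Schwartz function \(\phi\),
\begin{align}
 W_j|f_n|&\le(1+C2^{j-l})\Big(W_j|f_l|+\sum_{i=l}^{n-1}W_j\eta_i\Big),\label{eq:mass}\\
 |T_j^\phi(f-f_l)|&\le C_\phi\big(2^{j-l}W_j|f_l|+\Delta_j\big).\label{eq:tail}
\end{align}
\end{lemma}

\begin{proof}
By dilation and translation we may take \(j=0\) and evaluate at \(0\). For \(i\ge0\) write \(H_ig(y)=\int g(yz)\kappa_i(z)\,dz\), where \(\kappa_i=h_{3\cdot4^{-i-1}}\). We have \(w(yz)\ge w(y)w(z)\) and \(\int\kappa_i(1+\rho)^N\le1+C2^{-i}\). Jensen's inequality then gives \(w\le(1+C2^{-i})H_iw\). As \(H_i\) is symmetric,
\[
 \int w|f_{i+1}|\le(1+C2^{-i})\int w\,H_i|f_{i+1}|=(1+C2^{-i})\int w\,(|f_i|+\eta_i).
\]
Iterating yields \eqref{eq:mass}, because \(\prod_{i\ge l}(1+C2^{-i})\le1+C'2^{-l}\).

Next, integrating \(D\phi\) along a geodesic gives
\begin{equation}\label{eq:lip}
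 |\phi(yz)-\phi(y)|\le C_\phi\,\rho(z)(1+\rho(z))^Nw(y).
\end{equation}
Hence \(|\phi-H_i\phi|\le C_\phi2^{-i}w\). Since \(f-f_l=\sum_{i\ge l}(\id-H_i)f_{i+1}\) in \(L^1\), we get from \eqref{eq:mass}
\[
 \Big|\int\phi\,(f-f_l)\Big|\le C_\phi\sum_{i\ge l}2^{-i}\int w|f_{i+1}|
 \le C_\phi\sum_{i\ge l}2^{-i}\Big(\int w|f_l|+\sum_{i'=l}^i\int w\eta_{i'}\Big).
\]
Exchanging the two sums gives \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rec}]
Inequality \eqref{eq:C} follows from \eqref{eq:tail} with \(l=j+\nu\), since \(|\varphi|\le Cw\). By \eqref{eq:WW} and \eqref{eq:mass},
\[
 W_j\mu_l\le CW_j|f_{l+\nu}|\le C\Big(\mu_j+\sum_{i=j+\nu}^{l+\nu-1}W_j\eta_i\Big).
\]
Also \(W_j\eta_i\le CW_jW_i\eta_i\le CW_j\Delta_i\) for \(i\ge j\). This proves \eqref{eq:B}, whatever the value of \(\nu\).

To prove \eqref{eq:A}, take \(j=0\) and evaluate all functions at \(0\). Until \(\nu\) is chosen, constants are independent of \(\nu\). Set
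\[
 \Theta\defeq\int\min\{1,\rho\}\,w\,|f_\nu| .
\]
Since \(w-w\circ\delta_2\ge\frac{\rho}{1+2\rho}\,w\ge\frac13\min\{1,\rho\}\,w\), we have
\begin{equation}\label{eq:drop}
 2^{-Q}W_1|f_\nu|\le\mu_0-\Theta/3 .
\end{equation}
We need a lower bound for \(\Theta\). With \(\tau=1-4^{-\nu}\in[3/4,1]\),
\[
 f_0(y)-h_\tau(y)\int\Phi f_\nu=\int\big(h_\tau(z^{-1}y)\,\id-h_\tau(y)\Phi(z)\big)f_\nu(z)\,dz .
\]
The kernel on the right satisfies
\[
 \int w(y)\,\big|h_\tau(z^{-1}y)\,\id-h_\tau(y)\Phi(z)\big|\,dy\le C\min\{1,\rho(z)\}\,w(z).
\]
For \(\rho(z)\le1\) this follows from \(|\Phi(z)-\id|\le C\rho(z)\), from \eqref{eq:lip} applied to \(h_\tau\), and from the symmetry of \(h_\tau\). For \(\rho(z)\ge1\) it follows from \(\int w(zy)h_\tau(y)\,dy\le Cw(z)\) and \(|\Phi|\le Cw\). Consequently
\[
 W_0|f_0|\le C|T_0^\Phi f_\nu|+C\Theta .
\]
On the other hand, Lemma~\ref{lem:heat} gives
\[
 \mu_0\le CW_0|f_0|+C2^\nu\Delta_0,\qquad
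 |T_0^\Phi f_\nu|\le|T_0^\Phi f|+C2^{-\nu}\mu_0+C\Delta_0 .
\]
We combine these three inequalities. For large \(\nu\) the term \(C2^{-\nu}\mu_0\) can be absorbed, and
\[
 \mu_0\le C_0\Theta+C2^\nu\big(\Delta_0+|T_0^\Phi f|\big),
\]
with \(C_0\ge1\) independent of \(\nu\). By \eqref{eq:mass} we have \(\mu_1\le(1+C2^{-\nu})(W_1|f_\nu|+W_1\eta_\nu)\), and \(W_1\eta_\nu\le2^{Q+\nu}\Delta_0\). Together with \eqref{eq:drop}, this yields
\[
 \mu_1\le2^Q(1+C2^{-\nu})\Big(1-\frac1{3C_0}\Big)\mu_0+C2^\nu\big(\Delta_0+|T_0^\Phi f|\big).
\]
It remains to fix \(\nu\) so large that the coefficient of \(\mu_0\) is less than \(2^Q\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pot}]
Decreasing \(\varepsilon\), we may assume that \(\sigma\defeq Q-s-\varepsilon>0\). Since \((Q-s)(p-1)=s\),
\begin{equation}\label{eq:gain}
 \sigma(p-1)-s=-\varepsilon(p-1)<0 .
\end{equation}
Put \(a_j\defeq2^{-js}\mu_j\), \(b_j\defeq2^{-js}\Delta_j\), \(c_j\defeq2^{-js}|T_j^\Phi f|\) and \(b\defeq\sum_jb_j\). By \eqref{eq:Wbounds} and \eqref{eq:Delta},
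\begin{equation}\label{eq:apriori}
 \sup_j\|a_j\|_{L^{p,1}}+\sum_j\|b_j\|_{L^{p,1}}\le C\|f\|_{L^1}.
\end{equation}
In view of \eqref{eq:C}, it suffices to prove the theorem with \(a_j\) in place of \(2^{-js}|T_j^\varphi f|\). Inequality \eqref{eq:A} gives
\begin{equation}\label{eq:A2}
 a_{j+1}\le2^\sigma a_j+C(b_j+c_j).
\end{equation}
Let \(J\) be a large integer. Below, \(C\) is independent of \(J\), while \(C_J\) may depend on it.

\medskip
\noindent\emph{Proof of \eqref{eq:potF}.} Iterating \eqref{eq:A2}, and summing \eqref{eq:B} over \(l\), we obtain
\begin{align}
 \sum_{l=j+1}^{j+J}a_l&\le C2^{J\sigma}\big(a_j+b+\sup_lc_l\big),\label{eq:near}\\
 W_j\Big(\sum_{l>j+J}a_l\Big)&\le C\big(2^{-Js}a_j+\M b\big).\label{eq:far}
\end{align}
Fix \(j_0<j_1\), and set
\[
 S_j\defeq\sum_{l=j_0}^ja_l,\qquad S\defeq S_{j_1},\qquad Y\defeq a_{j_0}+b+\M b+\sup_lc_l .
\]
Let \(\Lambda\defeq C_12^{J\sigma}\), where \(C_1\ge1\) will be chosen independently of \(J\). For \(\lambda>0\) let
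\[
 \Omega\defeq\{S>\Lambda\lambda\}\cap\{Y\le2^{-Js}\lambda\}.
\]
We claim that
\begin{equation}\label{eq:goodlambda}
 |\Omega|\le C2^{-Js}\Lambda^{-1}\,|\{S>11^{-N}\lambda\}| .
\end{equation}

Let \(x\in\Omega\). Since \(a_{j_0}(x)\le\lambda<S(x)\), there is \(j\in[j_0,j_1)\) with \(S_j(x)\le\lambda<S_{j+1}(x)\). Put \(B_x\defeq B(x,2^{-j})\). By \eqref{eq:harnack},
\[
 S_j\le11^N\lambda\quad\text{and}\quad S>11^{-N}\lambda\qquad\text{on }5B_x .
\]
If \(y\in\Omega\cap5B_x\), then \eqref{eq:near} at \(y\) gives \(S_{j+J}(y)\le C2^{J\sigma}\lambda\). This is at most \(\Lambda\lambda/2\) once \(C_1\) is large enough. Hence \(\sum_{l>j+J}a_l(y)>\Lambda\lambda/2\). Chebyshev's inequality and \eqref{eq:far} at \(x\) now give
\[
 |\Omega\cap5B_x|\le\frac{C|B_x|}{\Lambda\lambda}\big(2^{-Js}a_j(x)+\M b(x)\big)\le C2^{-Js}\Lambda^{-1}|B_x| .
\]
The radii of the balls \(B_x\) are bounded. By Vitali's lemma, there is a disjoint subfamily whose fivefold enlargements cover \(\Omega\). These balls lie in \(\{S>11^{-N}\lambda\}\), and \eqref{eq:goodlambda} follows.

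From \eqref{eq:goodlambda}, the definition of the Lorentz quasinorm and \eqref{eq:gain},
\[
 \|S\|_{L^{p,r}}\le C\big(\Lambda^{p-1}2^{-Js}\big)^{1/p}\|S\|_{L^{p,r}}+C_J\|Y\|_{L^{p,r}}
 \le C2^{-J\varepsilon(p-1)/p}\|S\|_{L^{p,r}}+C_J\|Y\|_{L^{p,r}} .
\]
The left-hand side is finite by \eqref{eq:apriori}, so for large \(J\) the first term on the right can be absorbed. By \eqref{eq:apriori} and the maximal theorem, \(\|Y\|_{L^{p,r}}\le C(\|f\|_{L^1}+\|\sup_lc_l\|_{L^{p,r}})\). No constant depends on \(j_0\) or \(j_1\), and we conclude by letting \(j_0\to-\infty\) and \(j_1\to\infty\).

\medskip
\noindent\emph{Proof of \eqref{eq:potB}.} Let \(v\defeq\min\{a_{j+J},2^{J\sigma}a_j\}\). By \eqref{eq:A2},
\[
 a_{j+J}\le v+C_J\sum_{l=j}^{j+J-1}(b_l+c_l).
\]
By \eqref{eq:harnack}, \(a_j^{p-1}\le CW_j(a_j^{p-1})\). Using the symmetry of \(W_j\), H\"older's inequality and \eqref{eq:B}, we get
\[
 \int v^p\le C2^{J\sigma(p-1)}\int a_j^{p-1}\,W_ja_{j+J}
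 \le C2^{J(\sigma(p-1)-s)}\Big(\|a_j\|_{L^p}+C_J\sum_{l=j}^{j+J+\nu}\|b_l\|_{L^p}\Big)^p .
\]
For large \(J\), \eqref{eq:gain} therefore gives
\[
 \|a_{j+J}\|_{L^p}\le\tfrac12\|a_j\|_{L^p}+C_J\sum_{l=j}^{j+J+\nu}\big(\|b_l\|_{L^p}+\|c_l\|_{L^p}\big).
\]
The sequence \(\|a_j\|_{L^p}\) is bounded, so this inequality can be iterated down to \(j=-\infty\). Young's inequality on \(\Z\) and \eqref{eq:apriori} finish the proof.
\end{proof}

\section{\texorpdfstring{\(L^1\)}{L1} estimates}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let \(Q\ge2\), and let \(A(D)\) be a homogeneous left-invariant operator of order \(k\ge1\) on \(G\) from \(V\) to \(E\). The following are equivalent:
\begin{enumerate}[(a)]
\item the Sobolev inequality \eqref{eq:sob} holds;
\item \(A(D)\) is maximally hypoelliptic and canceling;
\item for \(1\le\ell\le\min\{k,Q-1\}\), \(p=Q/(Q-\ell)\) and \(1\le r\le\infty\), the estimate \eqref{eq:strong} holds for all \(u\in C_c^\infty(G;V)\), \(f\in L^1(G;E)\) and \(g_\beta\in L^{p,r}(G;E)\).
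\end{enumerate}
\end{theorem}

That (a) implies (b) is the content of the next two propositions.

\begin{proposition}\label{prop:nec1}
If \eqref{eq:sob} holds, then \(A(D)\) is maximally hypoelliptic.
\end{proposition}

\begin{proof}
Suppose that it is not. By Theorems~\ref{thm:VSY} and~\ref{thm:HN}, \(d\pi(A)v=0\) for some nontrivial irreducible \(\pi\) and some nonzero \(v\in V\otimes\Hil_\pi^\infty\). We first construct a nonzero homomorphism \(\xi\colon G\to\R\) and a nonzero \(u\in C^\infty(G;V)\) such that
\begin{equation}\label{eq:slab}
 A(D)u=0,\qquad|D^ju|\le C_{j,M}(1+|\xi|)^{-M}\quad\text{for all }j,M .
\end{equation}

If \(\pi\) is a character \(e^{i\xi}\), then the real matrix \(\sum_\gamma A^\gamma(X_{\gamma_1}\xi)\dotsm(X_{\gamma_k}\xi)\) annihilates some nonzero \(v_0\in V\). We take \(u=(\theta\circ\xi)v_0\) with \(0\ne\theta\in C_c^\infty(\R)\).

Otherwise, we realize \(\pi\) on \(L^2(\R^{n-1}\times\R)\), \(n\ge1\), by means of a weak Malcev basis through a polarizing subalgebra. The smooth vectors are then the Schwartz functions \cite[Section 4.1]{CG}. All the basis vectors but the last span an ideal of codimension one. So the last coordinate on \(G\) is a homomorphism \(\xi\), and
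\[
 \|(\pi(x)\phi)(\cdot,t)\|_{L^2}=\|\phi(\cdot,t+\xi(x))\|_{L^2}.
\]
By the Cauchy--Schwarz inequality, \(\langle\pi(x)\phi,\phi'\rangle\) decays rapidly in \(\xi(x)\) whenever \(\phi,\phi'\) are smooth vectors. Let \(v'\in\Hil_\pi^\infty\) be a nonzero component of \(v\), and put \(u(x)=\operatorname{Re}\langle\pi(x)v,v'\rangle\in V\). Then \(u(0)\ne0\) and \(X_\gamma u(x)=\operatorname{Re}\langle\pi(x)d\pi(X_\gamma)v,v'\rangle\), so \eqref{eq:slab} holds.

Fix \(\chi\in C_c^\infty(B(0,2))\) equal to \(1\) on \(B(0,1)\). For \(R\ge1\) let
\[
 u_R\defeq(\chi\circ\delta_{1/R})\,u,\qquad I(R)\defeq\sum_{j<k}\int_{B(0,R)}|D^ju| .
\]
By the Leibniz rule, \(\|A(D)u_R\|_{L^1}\le CR^{-1}I(2R)\). Choose \(X\in\g_1\) with \(X\xi=1\). Integration by parts gives \(\int|\xi|^i|g|\le\int|\xi|^{i+1}|Xg|\) for \(g\in C_c^\infty\) and \(i\ge0\). Therefore
\[
 I(R)\le C\int(1+|\xi|)^{k-1}|D^{k-1}u_R| .
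\]
Let \(\alpha=1/(2kQ)\). By \eqref{eq:slab}, the region \(\{|\xi|>R^\alpha\}\) contributes \(O(R^{-1})\) to this integral. Since \(\xi\) is a linear function of the first layer, the rest of \(B(0,2R)\) has measure at most \(CR^{Q-1+\alpha}\). H\"older's inequality and \eqref{eq:sob} give
\[
 I(R)\le CR^{\alpha(k-1)+(Q-1+\alpha)/Q-1}I(2R)+CR^{-1}\le CR^{-1/(2Q)}I(2R)+CR^{-1}.
\]
The function \(I\) is nondecreasing and eventually positive. It follows that \(I(2R)\ge2^{Q+1}I(R)\) for all large \(R\). This contradicts the bound \(I(R)\le CR^Q\) given by \eqref{eq:slab}.
\end{proof}

\begin{proposition}\label{prop:nec2}
Let \(A(D)\) be maximally hypoelliptic, \(1\le\ell\le\min\{k,Q-1\}\) and \(1\le q<\infty\). If
\begin{equation}\label{eq:hardy}
 \Big(\int_G\big(\|x\|^{Q-\ell}|D^{k-\ell}u(x)|\big)^q\frac{dx}{\|x\|^Q}\Big)^{1/q}\le C\|A(D)u\|_{L^1}
\end{equation}
for all \(u\in C_c^\infty(G;V)\), then \(A(D)\) is canceling.
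\end{proposition}

Note that \eqref{eq:sob} is the case \(\ell=1\), \(q=Q/(Q-1)\) of \eqref{eq:hardy}.

\begin{proof}
Let \(e\in E_A\), and let \(\theta\in C_c^\infty(B(0,1))\) be nonnegative with integral \(1\). With \(\chi\) as in the previous proof and \(R\ge2\), set
\begin{equation}\label{eq:test}
 v_R\defeq\theta*\big((\Gamma-P\log R)e\big),\qquad u_R\defeq(\chi\circ\delta_{1/R})\,v_R .
\end{equation}
By Proposition~\ref{prop:cancel}, \(A(D)v_R=\theta e\). Since \(\Gamma-P\log R=R^{k-Q}\,\Gamma\circ\delta_{1/R}\), we have \(|D^jv_R|\le C_jR^{k-Q-j}|e|\) on \(B(0,2R)\setminus B(0,R)\). The Leibniz rule then gives
\begin{equation}\label{eq:testbound}
 \|A(D)u_R\|_{L^1}\le C|e|,\qquad\text{uniformly in }R\text{ and }\theta .
\end{equation}
On \(B(0,R)\) we have \(D^{k-\ell}u_R=\theta*D^{k-\ell}\Gamma e\), because \(k-\ell>k-Q\). Let \(R\to\infty\), and then let \(\theta\) tend to \(\delta\). By Fatou's lemma, the left-hand side of \eqref{eq:hardy} is finite for \(u=\Gamma e\). But \(D^{k-\ell}\Gamma e\) is a kernel of type \(\ell\), so it must vanish. Hence \(\delta e=A(D)(\Gamma e)=0\).
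\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have just seen that (a) implies (b), and (a) is a special case of (c). Assume (b), and let \(A(D)u=f+\sum_\beta X_\beta g_\beta\). Take \(\Phi\) from Corollary~\ref{cor:Phi} with \(c=\id\). Then \(T_j^\Phi f=-\sum_\beta T_j^\Phi(X_\beta g_\beta)\). Integrating by parts \(\ell\) times, we get
\[
 2^{-j\ell}|T_j^\Phi f|\le C\sum_\beta W_j|g_\beta|\le C\sum_\beta\M g_\beta .
\]
Let \(\gamma\in\Ind_{k-\ell}\) and \(K=X_\gamma\Gamma\). By \eqref{eq:pieces} and \eqref{eq:potF} with \(s=\ell\),
\[
 \Big\|\sum_j|f*K_j|\Big\|_{L^{p,r}}\le C\Big(\|f\|_{L^1}+\sum_\beta\|g_\beta\|_{L^{p,r}}\Big).
\]
Next, \((X_\beta g_\beta)*K_j=g_\beta*(2^{jQ}\kappa_\beta\circ\delta_{2^j})\), where \(\kappa_\beta=X^R_{\beta_\ell}\dotsm X^R_{\beta_1}K_0\) belongs to \(C_c^\infty\) and has integral zero. The sums of these convolution operators over \(|j|\le n\) are bounded on \(L^q\), \(1<q<\infty\), uniformly in \(n\) \cite[Chapter XIII, Section 5]{Stein}. By interpolation they are uniformly bounded on \(L^{p,r}\).

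Thus the \(L^{p,r}\) norm of \(\sum_{|j|\le n}(A(D)u)*K_j\) is bounded by the right-hand side of \eqref{eq:strong}, uniformly in \(n\). By \eqref{eq:rep} this sum converges pointwise to \(X_\gamma u\), and Fatou's lemma gives (c).
\end{proof}

\section{Hardy and \texorpdfstring{\(L^\infty\)}{L-infinity} inequalities}

In this section maximal hypoellipticity is an assumption. It is not necessary in general, as the inequality \(\|u\|_{L^\infty}\le\|\partial_1\partial_2u\|_{L^1}\) on \(\R^2\) shows. Part (b) below extends the theorem of Rai\c{t}\u{a} \cite{Raita} on weakly canceling operators.

\begin{theorem}\label{thm:hardy}
Let \(Q\ge2\) and let \(A(D)\) be maximally hypoelliptic.
\begin{enumerate}[(a)]
\item Let \(1\le\ell\le\min\{k,Q-1\}\) and \(1\le q\le Q/(Q-\ell)\). Then \eqref{eq:hardy} holds on \(C_c^\infty(G;V)\) if and only if \(A(D)\) is canceling.
\item Let \(k\ge Q\). Then \(\|D^{k-Q}u\|_{L^\infty}\le C\|A(D)u\|_{L^1}\) holds on \(C_c^\infty(G;V)\) if and only if \(Pe=0\) for every \(e\in E_A\), where \(P\) is the polynomial of Theorem~\ref{thm:VSY}.
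\end{enumerate}
\end{theorem}

\begin{proof}
(a) Necessity is Proposition~\ref{prop:nec2}. By H\"older's inequality in Lorentz spaces, the left-hand side of \eqref{eq:hardy} is at most \(C\|D^{k-\ell}u\|_{L^{p,q}}\) with \(p=Q/(Q-\ell)\). So sufficiency follows from Theorem~\ref{thm:main}.

(b) For \(\gamma\in\Ind_{k-Q}\) we have \(X_\gamma\Gamma=\Gamma_\gamma+c_\gamma\log\|x\|\), where \(\Gamma_\gamma\) is bounded and homogeneous of degree \(0\), and \(c_\gamma=X_\gamma P\) is constant. Moreover, \(Pe=0\) if and only if \(c_\gamma e=0\) for all \(\gamma\).

Suppose that the estimate holds and that \(e\in E_A\). The functions \eqref{eq:test} satisfy
\[
 X_\gamma u_R(0)=(\theta*X_\gamma\Gamma e)(0)-(\log R)\,c_\gamma e .
\]
This is bounded in \(R\) by \eqref{eq:testbound}, so \(c_\gamma e=0\).

Conversely, suppose that each \(c_\gamma\) vanishes on \(E_A\). Let \(f=A(D)u\), so that \(\int f=0\). By Theorem~\ref{thm:VSY}, \(X_\gamma u-f*X_\gamma\Gamma\) is constant. It tends to \(0\) at infinity because \(\int f=0\), so it vanishes. By translation invariance it now suffices to bound \(\int c_\gamma f(y)\log\|y\|\,dy\).

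Take \(\Phi\) from Corollary~\ref{cor:Phi} with \(c=c_\gamma\), and take \(R\) such that \(\|y\|\le R\) on the support of \(u\). The decay of \(\Phi\) and the bound \(|\Phi(z)-c_\gamma|\le C\|z\|\) give
\[
 \Big|\int_0^R\Phi(\delta_{1/t}y)\,\frac{dt}t-c_\gamma\log\frac R{\|y\|}\Big|\le C\qquad\text{for }0<\|y\|\le R,
\]
with \(C\) independent of \(R\). When we integrate against \(f\), both the first term and the term \(c_\gamma\log R\) give zero. Hence \(\big|\int c_\gamma f(y)\log\|y\|\,dy\big|\le C\|f\|_{L^1}\).
\end{proof}

\section{Applications}

We begin with two examples that fall outside hypothesis (ii).

\begin{proposition}\label{prop:ex1}
Let \(G\) be non-abelian and let \(Z\in\g_2\setminus\{0\}\). Then
\[
 \|Du\|_{L^{Q/(Q-1),1}}\le C\big(\|\Lap u\|_{L^1}+\|Zu\|_{L^1}\big),\qquad u\in C_c^\infty(G;\R),
\]
but the operator \(A(D)u=(\Lap u,Zu)\) does not satisfy {\rm(ii)}.
\end{proposition}

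\begin{proof}
The operator \(A(D)\) is maximally hypoelliptic because \(\Lap\) is. Let \(e\in E_A\). Since \(Q\ge4\), the function \(\Gamma e\) is homogeneous of negative degree, so it tends to \(0\) at infinity. By Proposition~\ref{prop:cancel}, it is constant along the unbounded curve \(t\mapsto x\exp(tZ)\) for every \(x\notin\exp(\R Z)\). So \(\Gamma e=0\) and \(e=0\), and Theorem~\ref{thm:main} applies.

Now suppose that \(L(D)\circ A(D)=0\). Apply this to \(u=e^{\xi\cdot x'}\), where \(x'\in\R^m\) is the first layer of \(x\). We get \(|\xi|^2\Sym(L)(\xi)[(1,0)]=0\) for all \(\xi\), so (ii) fails.
\end{proof}

On \(\mathbb H^n=\mathbf C^n\times\R\), let \(\dbar\) be the tangential Cauchy--Riemann operator built from the fields \(\bar Z_j=\partial_{\bar z_j}-iz_j\partial_t\).

\begin{proposition}\label{prop:ex2}
Let \(1\le q\le n-1\). The operator \(A(D)=(\dbar,\dbar^*)\) on \((0,q)\)-forms on \(\mathbb H^n\) satisfies the conditions of Theorem~\ref{thm:main}. In particular \eqref{eq:dbar} holds for smooth compactly supported forms. If \(n=2\), the only left-invariant differential operator \(L(D)\) with \(L(D)\circ A(D)=0\) is \(L(D)=0\).
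\end{proposition}

\begin{proof}
The operator \(A^t(D)A(D)\) is the Kohn Laplacian \(\Box_b\), which is hypoelliptic in these degrees \cite{FS74}. Take \(\theta\in C_c^\infty((0,\infty))\) with integral \(1\), and let
\[
 \Psi(z,t)\defeq\int_0^\infty\theta(\lambda)\,e^{i\lambda t-\lambda|z|^2}\,d\lambda .
\]
Then \(\Psi\) is Schwartz, \(\Psi(0)=1\) and \(\bar Z_j\Psi=0\) for all \(j\). For constant forms \(\alpha\) and \(\alpha'\) of degrees \(q+1\) and \(q-1\),
\[
 A^t(D)(\bar\Psi\alpha,\Psi\alpha')=\dbar^*(\bar\Psi\alpha)+\dbar(\Psi\alpha')=0 .
\]
By Proposition~\ref{prop:cancel}(c), \(A(D)\) is canceling.

If \(n=2\), then \(q=1\) and \(A(D)A^t(D)\) is diagonal. Its entries are the nonzero scalar operators \(\Box_b\) on \((0,2)\)-forms and on functions. If \(L(D)\circ A(D)=0\), then the complex linear and antilinear parts of \(L(D)\) both annihilate \(A(D)A^t(D)\). They vanish because the complex enveloping algebra of \(\g\) has no zero divisors.
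\end{proof}

By duality, \eqref{eq:strong} produces bounded solutions of underdetermined systems. For instance, the gradient satisfies (i) and (ii) \cite[Section 7]{VSY}. So for every \(h\in L^{Q,\infty}(G)\), the equation \(\sum_iX_iY_i=h\) has a solution \(Y\in L^\infty\) with \(DY\in L^{Q,\infty}\).

\begin{corollary}
Let \(A(D)\) be maximally hypoelliptic and canceling, \(1\le\ell\le\min\{k,Q-1\}\) and \(1<r\le\infty\). Given \(h_\gamma\in L^{Q/\ell,r}(G;V)\) for \(\gamma\in\Ind_{k-\ell}\), there is \(Y\colon G\to E\) with
\[
 A^t(D)Y=\sum_\gamma X_\gamma^th_\gamma,\qquad
 \|Y\|_{L^\infty}+\|D^\ell Y\|_{L^{Q/\ell,r}}\le C\sum_\gamma\|h_\gamma\|_{L^{Q/\ell,r}} .
\]
\end{corollary}

\begin{proof}
Let \(p=Q/(Q-\ell)\). Consider the subspace of \(L^1\times(L^{p,r'})^{\Ind_\ell}\) formed by those \((f,(g_\beta))\) for which \(f+\sum_\beta X_\beta g_\beta=A(D)u\) with \(u\in C_c^\infty\). By \eqref{eq:strong}, the functional \(\sum_\gamma\int\langle h_\gamma,X_\gamma u\rangle\) is well defined and bounded on this subspace. A Hahn--Banach extension is represented by some \(Y\in L^\infty\) and \(Y_\beta\in L^{Q/\ell,r}\). Taking \(f=A(D)u\) and all \(g_\beta=0\) gives the equation. Taking \(u=0\), a single nonzero \(g_\beta\in C_c^\infty\) and \(f=-X_\beta g_\beta\) gives \(Y_\beta=X_\beta^tY\).
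\end{proof}

Theorem~\ref{thm:pot} also carries Stolyarov's theorem \cite{Sto22} over to \(G\).

\begin{corollary}
Let \(\mathcal W\) be a weak\(^*\) closed subspace of \(\Sch'(G;E)\) that is invariant under left translations and dilations and contains no \(\delta e\) with \(e\ne0\). Let \(K\) be a kernel of type \(s\in(0,Q)\), let \(p=Q/(Q-s)\) and let \(\varphi\in\Sch\). Then
\[
 \|f*K\|_{L^{p,1}}+\sum_{j\in\Z}2^{-js}\|T_j^\varphi f\|_{L^p}\le C\|f\|_{L^1}\qquad\text{for all }f\in\mathcal W\cap L^1 .
\]
\end{corollary}

\begin{proof}
By the bipolar theorem, the values at \(0\) of the Schwartz functions that annihilate \(\mathcal W\) fill \(E\). So there is \(\Phi\) with \(\Phi(0)=\id\) and \(T_j^\Phi f=0\) for all \(f\in\mathcal W\) and all \(j\). Apply Theorem~\ref{thm:pot} with \(r=1\), together with \eqref{eq:pieces}.
\end{proof}

We end on \(\R^n\), where homogeneous spaces are taken modulo polynomials \cite[Chapter 5]{Triebel}. The reduction to a dual estimate, and the use of the spherical mean of the Hodge projection, follow Ars\'enio \cite{Ars1,Ars2}.

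\begin{theorem}\label{thm:hodge}
Let \(1\le l\le n-1\), \(1<p<\infty\) and \(1<q\le\infty\), and let \(\mathcal X\) be \(\dot B^{n/p}_{p,q}(\R^n)\) or \(\dot F^{n/p}_{p,q}(\R^n)\). For every \(l\)-form \(v\) with coefficients in \(\mathcal X\), there is an \(l\)-form \(u\) with \(du=dv\) and \(\|u\|_{L^\infty}+\|u\|_{\mathcal X}\le C\|v\|_{\mathcal X}\).
\end{theorem}

\begin{proof}
Put \(s=n/p\), so that \(p'=n/(n-s)\). The space \(\mathcal X\) is the dual of \(\mathcal Y\), where \(\mathcal Y\) is \(\dot B^{-s}_{p',q'}\) or \(\dot F^{-s}_{p',q'}\). Let \(\Pi\) be the projection onto exact forms, which is bounded on \(\mathcal X\) and on \(\mathcal Y\). Its symbol \(\Pi(\xi)=|\xi|^{-2}\,\xi\wedge\iota_\xi\) is real and even, and its mean over the unit sphere is \((l/n)\,\id\).

Let \(\psi\) be a radial Littlewood--Paley function with \(\hat\psi\ge0\). Define \(\Phi\in\Sch\) by \(\hat\Phi(\xi)=c\,\hat\psi(\xi)\Pi(\xi)\), with \(c>0\) chosen so that \(\Phi(0)=\id\). Let \(\Sch_0\) be the space of Schwartz \(l\)-forms with all moments zero. For \(f\in\Sch_0\), the functions \(T_j^\psi f\) are the Littlewood--Paley pieces of \(f\), and \(T_j^\Phi f=c\,T_j^\psi\Pi f\).

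We apply Theorem~\ref{thm:pot} with the exponent \(p'\). In the Besov case we use \eqref{eq:potB} with \(r=q'\). In the Triebel--Lizorkin case we use \eqref{eq:potF} with \(r=p'\), and the inclusions \(\ell^1\subset\ell^{q'}\subset\ell^\infty\). In both cases,
\[
 \|f\|_{\mathcal Y}\le C\big(\|f\|_{L^1}+\|\Pi f\|_{\mathcal Y}\big),\qquad f\in\Sch_0 .
\]
So \((f,\Pi f)\mapsto\langle v,f\rangle\) is a bounded functional on a subspace of \(L^1\times\mathcal Y\). By the Hahn--Banach theorem, \(v=u+\Pi g\) with \(\|u\|_{L^\infty}+\|g\|_{\mathcal X}\le C\|v\|_{\mathcal X}\). Then \(u=v-\Pi g\) has the required norm in \(\mathcal X\), and \(du=dv\).
\end{proof}

\end{document}
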